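\documentclass{amsproc}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[Periodic data and uniform expansion]{Periodic data, uniform expansion and the Lyapunov exponents of linear cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a $C^{1+\alpha}$ map which is topologically conjugate to an expanding map, and has the same eigenvalues at corresponding periodic points, is itself expanding. The dimension is arbitrary and no regularity of the conjugacy is assumed. This settles the expanding case of the periodic data form of a question of A. Katok. The proof shows that over a topologically exact local diffeomorphism with a repelling periodic point, the periodic data of a H\"older cocycle determine its Lyapunov exponents for every ergodic measure, although no general closing lemma is available.
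\end{abstract}
\maketitle

\section{Introduction and statement of results}
Let $f$ be a $C^1$ local diffeomorphism of a closed connected Riemannian manifold $M$. The \emph{periodic data} of $f$ are the eigenvalues of the maps $Df^n_q$ with $f^nq=q$. We call $f$ \emph{expanding} if
\[\max_{x\in M}\|(Df^n_x)^{-1}\|<1\]
for some $n\geq1$. Periodic data are the basic invariants in the smooth classification of expanding maps and Anosov diffeomorphisms \cite{SS,dL,DG}. Their influence on non-periodic orbits is described by the following case of a theorem of B. Kalinin \cite{Ka}.

\begin{theorem}\label{kalinin}
The Lyapunov exponents of a H\"older continuous invertible matrix cocycle over an expanding map, with respect to any ergodic measure, are limits of its Lyapunov exponents along periodic orbits.
\end{theorem}

In results of this kind uniform hyperbolicity is a hypothesis, and one may ask whether it can instead be read off from the invariants. Katok asked whether a diffeomorphism which is H\"older conjugate to an Anosov diffeomorphism must be Anosov. A. Gogolev \cite{Go} showed that it need not be. This leaves the question of whether a map which has both the topological dynamics and the periodic data of a uniformly hyperbolic system is uniformly hyperbolic. We answer that question for expanding maps.

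Throughout, $C^{1+\alpha}$ means that the derivative is H\"older continuous with some positive exponent, and eigenvalues and Lyapunov exponents are counted with multiplicity.

\begin{theorem}\label{main}
Let $f\colon M\to M$ and $g\colon M'\to M'$ be $C^{1+\alpha}$ local diffeomorphisms of closed connected manifolds, and let $h\colon M\to M'$ be a homeomorphism with $h\circ f=g\circ h$. Suppose that $g$ is expanding, and that $Df^n_q$ and $Dg^n_{h(q)}$ have the same eigenvalues whenever $f^nq=q$. Then $f$ is expanding.
\end{theorem}

When the periodic data are constant, neither a model $g$ nor a conjugacy is needed, and only the moduli of the eigenvalues matter. Recall that $f$ is \emph{topologically exact} if every nonempty open set is mapped onto $M$ by some iterate. A point $q=f^nq$ is \emph{repelling} if all eigenvalues of $Df^n_q$ have modulus greater than one.

\begin{theorem}\label{constant}
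Let $f$ be a topologically exact $C^{1+\alpha}$ local diffeomorphism of a closed connected manifold $M$. Suppose that $f$ has a repelling periodic point and that all of its repelling periodic orbits have the same Lyapunov exponents. Then every ergodic measure has these exponents, and $f$ is expanding.
\end{theorem}

By the theorems of M. Shub \cite{Sh} and M. Gromov \cite{Gr}, the map in Theorem \ref{constant} is therefore topologically conjugate to an endomorphism of an infranilmanifold.

The difficulty in both theorems is to exclude invariant measures with a zero exponent. Such measures are outside the scope of the periodic approximation theorem of Z. Wang and W. Sun \cite{WS}, which concerns hyperbolic measures. Theorem \ref{kalinin} applies if $h^{-1}$ is H\"older continuous, but that already forces the inverse branches of $f$ to shrink diameters exponentially, which is most of what has to be proved. The work of J. DeWitt and Gogolev \cite{DG} on constant periodic data likewise concerns H\"older cocycles over a uniformly hyperbolic base. A. Castro, K. Oliveira and V. Pinheiro \cite{COP} proved that a map conjugate to an expanding map is expanding if the averages of $\log\|(Df)^{-1}\|$ over periodic orbits are uniformly negative. For conformal maps, and so in dimension one, this gives Theorem \ref{main}. In general their hypothesis is not a condition on eigenvalues. We know of no earlier proof of Theorem \ref{main} for non-conformal maps in any dimension greater than one.

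Our argument uses the freedom to choose many different backward orbits of one point. It does not settle the corresponding question for Anosov diffeomorphisms.

We deduce Theorems \ref{main} and \ref{constant} from a result about cocycles. By a \emph{H\"older cocycle} over $f$ we mean a real vector bundle $E\to M$ of finite rank with H\"older transition functions, together with a H\"older bundle map $\cA\colon E\to E$ which covers $f$ and is invertible on each fibre. We write $\cA^n_x\colon E_x\to E_{f^nx}$ for its iterates, and give $E$ a continuous Euclidean structure.

\begin{theorem}\label{cocycle}
Let $f$ be a topologically exact $C^1$ local diffeomorphism of a closed connected manifold which has a repelling periodic point. Let $\cA$ be a H\"older cocycle of rank $d$ over $f$, and let $\mu$ be an ergodic $f$-invariant Borel probability measure.
\begin{enumerate}
\item[(i)] Let $\cB$ be a H\"older cocycle over $f$ such that $\cA^n_q$ and $\cB^n_q$ have the same eigenvalues for every repelling point $q=f^nq$. Then $\cA$ and $\cB$ have the same Lyapunov exponents with respect to $\mu$.
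\item[(ii)] Suppose that the eigenvalues of $\cA^n_q$ have moduli $e^{n\chi_1},\ldots,e^{n\chi_d}$ for every repelling point $q=f^nq$. Then the Lyapunov exponents of $\cA$ with respect to $\mu$ are $\chi_1,\ldots,\chi_d$.
\end{enumerate}
\end{theorem}

No shadowing property is assumed in Theorem \ref{cocycle}. The map $f$ may have saddles or neutral orbits, and $\mu$ need not be a limit of periodic measures.

\section{Proof of Theorem \ref{cocycle}}
The proof extracts a representation from orbits homoclinic to a periodic point. This idea is due to W. Parry \cite{Pa}, and the comparison of such representations by their characters was used by M. Ceki\'c and T. Lefeuvre \cite{CL} for unitary cocycles. Homoclinic orbits play a similar role in the work of Z. Ji and J. Xie on multipliers of rational maps \cite{JX}. A general cocycle has no holonomies, so we construct the representation only on the dominant eigenspace of each exterior power. The main point is Lemma \ref{span}, which shows that this representation controls norms at \emph{every} point of $M$, with uniform constants.

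The hypotheses pass to iterates of $f$, and the conclusion for an iterate implies the conclusion for $f$. We may therefore assume that $f$ has a repelling fixed point $p$. By exactness, the set $\bigcup_{m\geq0}f^{-m}\{x\}$ is dense for every $x\in M$. We work with the inverse maps
\[A(y,m):=(\cA^m_y)^{-1}\colon E_{f^my}\to E_y,\]
which satisfy $A(y,m+n)=A(y,m)A(f^my,n)$, and we define $B(y,m)$ from $\cB$ in the same way.

Call a H\"older cocycle \emph{irreducible} if it has no invariant H\"older subbundle other than zero and the whole bundle. Our first lemma is a H\"older version of R. Zimmer's construction of the algebraic hull; see \cite{Zi,Fe}.

\begin{lemma}\label{hull}
For every H\"older cocycle $\cA$ over $f$ there is a H\"older cocycle with the same eigenvalues at all periodic points, and the same Lyapunov exponents for all ergodic measures, each of whose exterior powers is a direct sum of irreducible cocycles.
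\end{lemma}
\begin{proof}
Among the real algebraic subgroups $G\subseteq GL_d(\RR)$ for which the frame bundle of $E$ has an $\cA$-invariant H\"older reduction $\cP$ with structure group $G$, choose a minimal one. This is possible by the descending chain condition.

Let $V$ be a rational representation of $G$ and let $K$ be an invariant H\"older subbundle of $\cP\times_GV$. We claim that $K$ is associated to a $G$-invariant subspace of $V$. The bundle $K$ defines a $G$-equivariant, $\cA$-invariant H\"older map from $\cP$ to a Grassmannian of $V$. The image of the fibre over $x$ is a $G$-orbit $O_x$, and $O_{fx}=O_x$. Since the preimages of each point are dense, $O_y\subseteq\overline{O_x}$ for all $x,y\in M$. Orbits of real algebraic groups are locally closed submanifolds \cite[Section 3.1]{Zi}, so all the $O_x$ coincide. We thus obtain an invariant H\"older reduction of $\cP$ to the stabiliser of a point $V_0$ of this orbit. By minimality the stabiliser is $G$, which proves the claim.

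Now let $V$ be the direct sum of the quotients in a composition series of the $G$-module $\RR^d$. The cocycle on $\cP\times_GV$ is the block diagonal part of $\cA$ with respect to an invariant flag of subbundles. It therefore has the same periodic eigenvalues and Lyapunov exponents as $\cA$. In characteristic zero, tensor powers of a completely reducible representation are completely reducible \cite{Ch}. Hence each $\wedge^kV$ is a direct sum of irreducible $G$-modules, and by the claim the associated cocycles are irreducible.
\end{proof}

Choose coordinates near $p$ and an open ball $U$ centred at $p$ such that the local inverse $\varphi$ of $f$ fixing $p$ has Lipschitz constant $\theta<1$ on $\overline U$. The next three lemmas concern an arbitrary H\"older cocycle $\cA$, and will be applied later to exterior powers. Trivialise $E$ over $\overline U$. Let $P:=A(p,1)$, let $r$ be its spectral radius, and let $\pi\colon E_p\to T$ be its spectral projection for the eigenvalues of modulus $r$. For $y\in\overline U$ put $\Phi_N(y):=A(\varphi^Ny,N)$.

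\begin{lemma}\label{local}
There exist $\delta>0$ and a H\"older family of linear maps $L(y)\colon E_y\to T$, $y\in\overline U$, such that $L(p)=\pi$ and, uniformly in $y$,
\begin{equation}\label{asymp}
\Phi_N(y)=P^NL(y)+O(r^Ne^{-\delta N}).
\end{equation}
\end{lemma}
\begin{proof}
Let $\beta$ be a H\"older exponent of $\cA$, and work in the Banach algebra of $\beta$-H\"older matrix functions on $\overline U$. Write $\Phi_1\circ\varphi^i=P+R_i$. Then $R_i(p)=0$, $\|R_i\|=O(\theta^{\beta i})$ and $\Phi_{i+1}=(P+R_i)\Phi_i$. Fix $\varepsilon>0$ with $e^{2\varepsilon}\theta^\beta<1$. Using a norm on $E_p$ in which $\|P\|\leq re^\varepsilon$ gives $\|\Phi_i\|=O(r^ie^{\varepsilon i})$, and we also have $\|(P|_T)^{-i}\|=O(r^{-i}e^{\varepsilon i})$. Hence the series
\[L:=\pi+\sum_{i\geq0}(P|_T)^{-1-i}\pi R_i\Phi_i\]
converges in the H\"older norm, and $L(p)=\pi$. Since $\Phi_N=P^N+\sum_{i<N}P^{N-1-i}R_i\Phi_i$, the difference $\Phi_N-P^NL$ equals
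\[P^N(I-\pi)+\sum_{i<N}P^{N-1-i}(I-\pi)R_i\Phi_i-\sum_{i\geq N}(P|_T)^{N-1-i}\pi R_i\Phi_i.\]
The spectral radius of $P(I-\pi)$ is less than $r$, and $\|R_i\Phi_i\|=O((re^\varepsilon\theta^\beta)^i)$. Each of the three terms is therefore $O(r^Ne^{-\delta N})$ for some $\delta>0$.
\end{proof}

Let $\cH$ be the set of pairs $(z,m)$ with $z\in U$, $m\geq0$ and $f^mz=p$. For $(z,m)\in\cH$ define
\[H(z,m):=L(z)A(z,m)|_T\in\End(T).\]
In particular $H(p,0)$ is the identity. These maps are not assumed to be invertible.

\begin{lemma}\label{trace}
Let $(z_1,m_1),\ldots,(z_\ell,m_\ell)\in\cH$, and put $H_i:=H(z_i,m_i)$ and $n_N:=\ell N+\sum_im_i$. For all large $N$ there is a repelling point $q_N=f^{n_N}q_N$, which does not depend on $\cA$, such that
\begin{equation}\label{traces}
\tr A(q_N,n_N)=\tr\left(P^NH_1P^NH_2\cdots P^NH_\ell\right)+o(r^{\ell N}).
\end{equation}
\end{lemma}
\begin{proof}
Let $\psi_i$ be the branch of $f^{-m_i}$ which sends $p$ to $z_i$. Choose a closed ball $U'\subseteq U$ centred at $p$ on which each $\psi_i$ is defined and takes values in $U$. For large $N$ the map $\varphi^N\psi_i$ sends $U'$ to within $O(\theta^N)$ of $p$, and has Lipschitz constant $O(\theta^N)$. So $\varphi^N\psi_1\cdots\varphi^N\psi_\ell$ has a fixed point $q_N\in U'$, and this is a repelling fixed point of $f^{n_N}$. We have
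\[A(q_N,n_N)=\prod_{i=1}^\ell\Phi_N(\psi_iy_i)A(\psi_iy_i,m_i)\]
for certain points $y_i$ within $O(\theta^N)$ of $p$. The norm of $r^{-N}P^N$ grows at most polynomially. By \eqref{asymp} and H\"older continuity, the $i$th factor is therefore $P^NL(z_i)A(z_i,m_i)+O(r^Ne^{-\delta'N})$ for some $\delta'>0$. The main terms take values in $T$, so the trace of their product may be computed on $T$. This gives \eqref{traces}.
\end{proof}

\begin{lemma}\label{span}
Suppose that $\cA$ is irreducible. Then the only subspaces of $T$ preserved by every $H(z,m)$ are $0$ and $T$. Moreover, for every sufficiently large $m_0$ there is $C>0$ such that for all $x\in M$ and $v\in E_x$,
\begin{equation}\label{norms}
C^{-1}|v|\leq\max\left\{|L(y)A(y,m)v|\colon y\in U,\ m\leq m_0,\ f^my=x\right\}\leq C|v|.
\end{equation}
\end{lemma}
\begin{proof}
Let $T_0\subsetneq T$ be preserved by every $H(z,m)$, and define
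\[K_x:=\left\{v\in E_x\colon L(y)A(y,m)v\in T_0\text{ whenever }y\in U\text{ and }f^my=x\right\}.\]
The cocycle identity gives
\begin{equation}\label{incl}
A(y,m)K_{f^my}\subseteq K_y\qquad\text{for all }y\in M\text{ and }m\geq0.
\end{equation}
Finitely many pairs $(y,m)$ suffice to define a given $K_x$. Since $U$ is open and $f$ is a local diffeomorphism, each of these pairs continues to all $x'$ near $x$, and the corresponding linear equations depend on $x'$ in a H\"older manner. Thus $\dim K_x$ is upper semicontinuous, and takes its minimum value on a nonempty open set. Every point has a preimage under some iterate in that set. By \eqref{incl} the dimension is therefore constant.

It follows that near each point $K$ is defined by finitely many H\"older equations of constant rank, and that equality holds in \eqref{incl}. So $K$ is an invariant H\"older subbundle. We have $T_0\subseteq K_p$ by the choice of $T_0$, while the pair $(p,0)$ shows that $K_p\cap T\subseteq T_0$. Hence $K\neq E$, and irreducibility gives $K=0$ and $T_0=0$.

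Applied to $T_0=0$, this argument shows that each unit vector $v\in E_x$ satisfies $L(y)A(y,m)v\neq0$ for some $y\in U$ with $f^my=x$. Compactness of the unit sphere bundle gives the first inequality in \eqref{norms}. The second is immediate.
\end{proof}

Suppose now that $\cA$ is a direct sum of irreducible cocycles, and use a trivialisation adapted to the sum. The series defining $L$ is then block diagonal. The space $T$ is the direct sum of the corresponding spaces for those summands whose spectral radius at $p$ equals $r$. Applying Lemma \ref{span} to these summands, we find that $T$ is a semisimple module over the semigroup generated by the maps $H(z,m)$. Applying \eqref{norms} to the vector $A(z,m)v$, we also find that
\begin{equation}\label{key}
|A(z,m)v|\asymp\max\left\{|H(y,m+m')v|\colon y\in U,\ m'\leq m_0,\ f^{m'}y=z\right\}
\end{equation}
for all $v\in T$ and all $z\in M$ with $f^mz=p$. Here and below $\asymp$ means equality up to a factor bounded above and below independently of $z$, $m$ and $v$.

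We need one elementary fact. Let $\tau(N)=\sum_ic_i(N)\zeta_i^N$, where the $c_i$ are polynomials and the $\zeta_i$ are finitely many distinct complex numbers of modulus one. Then
\begin{equation}\label{recur}
|\tau(0)|\leq\limsup_{N\to\infty}|\tau(N)|.
\end{equation}
Indeed, if the right side is finite then the mean square of $\tau$ is bounded, which forces every $c_i$ to be constant. We may then let $N\to\infty$ along a sequence on which every $\zeta_i^N$ tends to $1$. The function $r^{-\ell N}\tr(P^NH_1\cdots P^NH_\ell)$ has this form, because every eigenvalue of $P|_T$ has modulus $r$.

We return to the cocycles of Theorem \ref{cocycle}. By Lemma \ref{hull} we may assume that all of their exterior powers are direct sums of irreducible cocycles. Let $r_1>\cdots>r_s$ be the distinct moduli of the eigenvalues of $A(p,1)$, and let $E_1,\ldots,E_s\subseteq E_p$ be the corresponding spectral subspaces. Put $F_j:=E_1\oplus\cdots\oplus E_j$ and $d_j:=\dim F_j$, and let $\omega_j$ span $\wedge^{d_j}F_j$, with $d_0=0$ and $\omega_0=1$. For $\wedge^k\cA$ the space $T$ is
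\[\RR\omega_j\quad\text{if }k=d_j,\qquad\omega_{j-1}\wedge E_j\quad\text{if }k=d_{j-1}+1.\]
When $f^mz=p$, let
\[G_j(z,m)\colon F_j/F_{j-1}\to A(z,m)F_j/A(z,m)F_{j-1}\]
be the map induced by $A(z,m)$, where both spaces carry their quotient norms. Identifying $F_j/F_{j-1}$ with $E_j$, we have
\begin{equation}\label{quot}
|G_j(z,m)v|=\frac{|\wedge^{d_{j-1}+1}A(z,m)(\omega_{j-1}\wedge v)|}{|\wedge^{d_{j-1}}A(z,m)\,\omega_{j-1}|}.
\end{equation}
In case (ii), define $\cB$ to be the constant cocycle on $M\times E_p$ which acts on $E_j$ as multiplication by $r_j^{-1}$. Its exponents are $\chi_1,\ldots,\chi_d$. In both cases we use primes for the objects defined from $\cB$; the numbers $r_j$ and $d_j$ are the same for $\cA$ and $\cB$.

\begin{lemma}\label{compare}
For each $j$ there is a linear isomorphism $J_j\colon E_j\to E_j'$ such that
\[|G_j(z,m)v|\asymp|G_j'(z,m)J_jv|\]
for all $v\in E_j$ and all $z\in M$ with $f^mz=p$.
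\end{lemma}
\begin{proof}
Fix $k$, and let $r$, $T$ and $H$ refer to $\wedge^k\cA$.

In case (i) the left side of \eqref{traces} is the same for $\wedge^k\cA$ and $\wedge^k\cB$, and so is the number $r$. Subtracting the two formulae and applying \eqref{recur} gives
\[\tr(H_1\cdots H_\ell)=\tr(H_1'\cdots H_\ell')\]
for every finite sequence of elements of $\cH$. Thus $T$ and $T'$ are semisimple modules with equal characters over the monoid generated by the pairs $(H(z,m),H'(z,m))$. Since the characteristic is zero, they are isomorphic. Let $J\colon T\to T'$ be an isomorphism, so that $JH(z,m)=H'(z,m)J$ on $\cH$. Using \eqref{key} for both cocycles with a common $m_0$, we obtain
\[|\wedge^kA(z,m)w|\asymp|\wedge^kB(z,m)Jw|\qquad(w\in T).\]
Taking $k=d_{j-1}$ and $k=d_{j-1}+1$, the lemma follows from \eqref{quot}.

In case (ii) the map $\wedge^kA(q,n)$ has spectral radius $r^n$ at every repelling point $q=f^nq$, so its trace is at most $\binom dkr^n$ in modulus. By \eqref{traces} and \eqref{recur}, the trace is bounded on the semigroup $S$ generated by the maps $r^{-m}H(z,m)$. The algebra spanned by $S$ acts faithfully and semisimply on $T$, so its trace form is nondegenerate. Pairing with a basis of this algebra chosen from $S$ shows that $S$ is bounded. By \eqref{key},
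\begin{equation}\label{upper}
|\wedge^kA(z,m)w|\leq Cr^m|w|\qquad(w\in T).
\end{equation}
If $k=d_j$, then one eigenvalue of $\wedge^kA(q,n)$ has modulus $r^n$ and the others are exponentially smaller. In this case $T$ is a line, and \eqref{traces} with $\ell=1$ gives $|H(z,m)|=r^m$. Hence by \eqref{key},
\begin{equation}\label{volume}
|\wedge^{d_j}A(z,m)\,\omega_j|\asymp\prod_{i\leq j}r_i^{m\dim E_i}.
\end{equation}
By \eqref{quot}, \eqref{upper} and \eqref{volume}, the maps $r_j^{-m}G_j(z,m)$ are bounded. By \eqref{volume} their determinants are bounded away from zero, so their inverses are bounded too. We may therefore take $J_j$ to be the identity.
\end{proof}

It remains to pass from the preimages of $p$ to the measure $\mu$. Write $F$ and $F'$ for the flags $(F_j)$ and $(F_j')$. In the compact bundle of pairs of flags of this type, let $Y$ be the closure of
\[Y_0:=\left\{(z,A(z,m)F,B(z,m)F')\colon z\in M,\ f^mz=p\right\}.\]
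The preimages of $p$ are dense, so $Y$ projects onto $M$. We claim that there is $C>0$ such that whenever $(x,V,V')\in Y$ and $f^ny=x$,
\begin{enumerate}
\item[(a)] the point $(y,A(y,n)V,B(y,n)V')$ belongs to $Y$, and
\item[(b)] for each $j$, corresponding singular values of the maps induced by $A(y,n)$ on $V_j/V_{j-1}$ and by $B(y,n)$ on $V_j'/V_{j-1}'$ agree to within a factor of $C$.
\end{enumerate}
For a point of $Y_0$ arising from $(z,m)$, statement (a) is the cocycle identity. The two maps in (b) are then
\[G_j(y,m+n)G_j(z,m)^{-1}\qquad\text{and}\qquad G_j'(y,m+n)G_j'(z,m)^{-1}.\]
They are intertwined by the maps $G_j'J_jG_j^{-1}$ at $(z,m)$ and at $(y,m+n)$, which by Lemma \ref{compare} are uniformly bounded together with their inverses. This proves (b) on $Y_0$. Both statements pass to the closure, because $f^n$ has a continuous inverse branch near $x$ which takes $x$ to $y$.

Let $\hat M$ be the space of sequences $\hat x=(x_0,x_1,\ldots)$ with $fx_{i+1}=x_i$, and let $\sigma$ be the shift $(x_0,x_1,\ldots)\mapsto(x_1,x_2,\ldots)$. There is an ergodic $\sigma$-invariant measure $\hat\mu$ whose image under $\hat x\mapsto x_0$ is $\mu$. The exponents of the cocycles $A(x_1,1)$ and $B(x_1,1)$ over $(\sigma,\hat\mu)$ are the negatives of those of $\cA$ and $\cB$ over $(f,\mu)$. By (a), the formula
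\[(\hat x,V,V')\mapsto(\sigma\hat x,A(x_1,1)V,B(x_1,1)V')\]
defines a continuous self-map of the compact set $\hat Y:=\{(\hat x,V,V')\colon(x_0,V,V')\in Y\}$, which projects onto $\hat M$. Averaging a lift of $\hat\mu$ and taking an ergodic component, we obtain an ergodic invariant measure $\nu$ on $\hat Y$ which projects to $\hat\mu$.

Over $\hat Y$ the two cocycles preserve the flags $V$ and $V'$ respectively. The Lyapunov spectrum of each with respect to $\nu$ is therefore the union of its spectra on the successive quotients. By (b), the spectra on $V_j/V_{j-1}$ and $V_j'/V_{j-1}'$ coincide. Hence $\cA$ and $\cB$ have the same exponents with respect to $\mu$, and Theorem \ref{cocycle} is proved.

\section{Proof of Theorems \ref{main} and \ref{constant}}
To pass from invariant measures to uniform estimates we use the following theorem of S. J. Schreiber \cite{Sc}; see also R. Sturman and J. Stark \cite{StSt}.

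\begin{theorem}\label{uniform}
Let $f$ be a continuous map of a compact metric space $X$, and let $a_n\colon X\to\RR$ be continuous functions satisfying $a_{n+m}\leq a_n\circ f^m+a_m$. Then
\[\lim_{n\to\infty}\frac1n\max_{x\in X}a_n(x)=\sup_\mu\lim_{n\to\infty}\frac1n\int a_n\,d\mu,\]
where the supremum is over the ergodic $f$-invariant Borel probability measures.
\end{theorem}

Take $a_n(x)=\log\|(Df^n_x)^{-1}\|$. The limit on the right is then minus the least Lyapunov exponent of $\mu$. So $f$ is expanding as soon as the exponents of all ergodic measures have a common positive lower bound, a criterion which also appears in \cite{AAS}.

In Theorem \ref{constant} the derivative $Df$ is a H\"older cocycle satisfying the hypothesis of Theorem \ref{cocycle}(ii). The numbers $\chi_i$ are positive, since they are the exponents of a repelling orbit. Every ergodic measure has these exponents, and therefore $f$ is expanding.

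Now assume the hypotheses of Theorem \ref{main}. An expanding map of a closed connected manifold is topologically exact and has periodic points \cite{Sh}. The same is then true of $f$, and its periodic points are repelling because their eigenvalues are those of $g$.

We next check that $h$ is H\"older continuous; no such claim is needed for $h^{-1}$. There are $\eta,c,C>0$ such that two points whose $g$-orbits remain $\eta$-close at times $0,\ldots,n$ are within $Ce^{-cn}$ of each other. Choose $\rho>0$ such that $h$ maps $\rho$-close points to $\eta$-close points, and let $\Lambda>1$ be a Lipschitz constant for $f$. If $\operatorname{dist}(x,y)\leq\rho\Lambda^{-n}$, then the $f$-orbits of $x$ and $y$ remain $\rho$-close at times $0,\ldots,n$. Hence $\operatorname{dist}(hx,hy)\leq Ce^{-cn}$, as required.

It follows that $\cB_x:=Dg_{h(x)}$ defines a H\"older cocycle over $f$ on the bundle $h^*TM'$. By hypothesis it has the same periodic eigenvalues as $\cA:=Df$. Theorem \ref{cocycle}(i) shows that the Lyapunov exponents of $f$ with respect to any ergodic measure $\mu$ equal those of $g$ with respect to $h_*\mu$. Since $g$ is expanding, these have a positive lower bound independent of $\mu$. By Theorem \ref{uniform}, $f$ is expanding.

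\end{document}
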